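\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}: \emph{#2.}\smallskip\par}

\title{Random rotations mix rapidly in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Performing P\'osa rotations at random gives a Markov chain on the Hamilton paths of a graph, known in polymer physics as the backbite algorithm. We prove that if $p\ge \log^{100}n/n$, then a.a.s.~this chain on $G(n,p)$ mixes in polynomial time from every initial path. The degree of the polynomial does not depend on $p$, and the range of $p$ is optimal up to a polylogarithmic factor. Dyer, Frieze and Jerrum asked, for dense graphs, whether some random walk on Hamilton cycles and near-Hamilton cycles is rapidly mixing. Our theorem gives a positive answer for random graphs, even very sparse ones.
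\end{abstract}

\section{Introduction}

A \emph{Hamilton path} in a graph $G$ is a path containing all the vertices, and a \emph{Hamilton cycle} is a cycle with the same property. There is a simple way to obtain one Hamilton path from another. If $v_1v_2\cdots v_n$ is a Hamilton path and $v_1v_i$ is an edge of $G$ with $i\ge 3$, then $v_{i-1}\cdots v_1v_i\cdots v_n$ is again a Hamilton path. This operation is a \emph{rotation} at the end $v_1$ with \emph{pivot} $v_i$. P\'osa \cite{Posa} used it to prove that the binomial random graph $G(n,p)$ is Hamiltonian when $p\ge C\log n/n$. His statement, like ours, holds \emph{asymptotically almost surely} (a.a.s.), that is, with probability $1-o(1)$.

This paper is about the use of rotations for sampling. The \emph{rotation chain} of $G$ is the following Markov chain on the set $\Omega$ of its Hamilton paths. With probability $1/2$ it stays at the current path $H$. Otherwise it picks a uniformly random end $x$ of $H$ and a uniformly random vertex $y$, and rotates at $x$ with pivot $y$ if $xy\in E(G)\setminus E(H)$. The transition matrix is symmetric, so the uniform distribution is stationary. The same move was introduced for the simulation of polymers by Mansfield \cite{Mansfield}, and is called a \emph{backbite}. Experiments on lattices suggest that it forgets the initial path quickly \cite{OFJK}, but even irreducibility is hard to prove. It was recently established for graphs containing a spanning squared path \cite{Kazazi} and for lattice boxes \cite{Boxes}.

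The classical sampling algorithms with proven guarantees take an indirect route. Dyer, Frieze and Jerrum \cite{DFJ}, for graphs of minimum degree $(1/2+\varepsilon)n$, and Frieze, Jerrum, Molloy, Robinson and Wormald \cite{FJMRW}, for random regular graphs of fixed degree, generate random $2$-factors until one of them is connected. The paper \cite{DFJ} ends by asking: ``is there a random walk on Hamilton cycles and (in some sense) `near-Hamilton cycles' which is rapidly mixing?'' For the complete graph such a walk is implicit in the work of Feder, Guetz, Mihail and Saberi \cite{FGMS}. Kleer, Patel and Stroh \cite{KPS} considered the chain which exchanges up to ten edges of a Hamilton cycle at a time. They proved that it is irreducible when the minimum degree is at least $n/2+7$, and rapidly mixing on dense monotone graphs. Their argument uses the fact that two cycles in a dense graph can be merged by changing a bounded number of edges, which fails in sparse graphs.

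We answer the question for random graphs, down to polylogarithmic average degree. The near-Hamilton cycles are the Hamilton paths, and the walk is the rotation chain itself.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for $p\ge \log^{100}n/n$, a.a.s.~the rotation chain of $G(n,p)$ has spectral gap at least $n^{-C}$. Consequently, for every initial path and every $0<\varepsilon\le 1/2$, the chain is within total variation distance $\varepsilon$ of the uniform distribution after $n^{C+2}\log(1/\varepsilon)$ steps.
\end{thm}

For $p\ll\log n/n$ there is a.a.s.~no Hamilton path, so only the power of the logarithm in the range of $p$ can be improved. The proof applies to every graph with the three properties in Definition \ref{def:pseudo}. It does not apply to all graphs of minimum degree $(1/2+\varepsilon)n$.

We compare the rotation chain with a chain on a larger state space by extending functions (see \cite{Smith} for this method). Suppose that some function on $\Omega$ is almost invariant under rotations. In Section \ref{sec:rotation} we transfer it to the $2$-factors whose cycles are all long. In Section \ref{sec:short} we show that it has negligible mass on the $2$-factors which pack many neighbors of one vertex into a short stretch. This allows us to extend it to all $2$-factors and near-$2$-factors, where canonical paths force it to be almost constant.

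\bigskip

\noindent\textbf{Notation}. The vertex set is always $V$, with $|V|=n$ sufficiently large, and spanning subgraphs are identified with their edge sets. We write $A_G$ for the adjacency matrix of $G$, $J$ for the all-ones matrix, $\|\cdot\|$ for the operator norm and $\oplus$ for symmetric difference. The number of pairs $(x,y)\in X\times Y$ with $xy\in G$ is $e_G(X,Y)$. For $f:\Omega\to\RR$ we put
\[ \cE(f)=\sum (f(H)-f(H'))^2, \]
where the sum is over unordered pairs of paths that differ by one rotation. Logarithms are natural, and we ignore rounding where it plays no role. Throughout,
\[ L=\log n,\qquad K=\lceil L/\log L\rceil,\qquad s=nL^{-20},\qquad b=nL^{-25},\qquad \gamma=L^{-40}. \]
Note that $n\le L^K\le nL$.

\section{Properties of random graphs}

We use the following concentration result of Oliveira \cite{Oliveira}.

\begin{thm}\label{thm:matrix}
Let $A$ be the adjacency matrix of a random graph on $n$ vertices with independent edges, in which all expected degrees are at most $D$, where $D\ge \log^2 n$. Then a.a.s.~$\|A-\EE A\|=O(\sqrt{D\log n})$.
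\end{thm}

\begin{defn}\label{def:pseudo}
A graph $G$ is \emph{pseudorandom} with parameter $d\ge L^{100}$ if
\begin{enumerate}[(i)]
\item all its degrees lie between $(1-\gamma)d$ and $(1+\gamma)d$,
\item $\|A_G-\frac dn J\|\le\gamma d$, and
\item $\sum_{3\le k\le L}c_kd^{-k}\le L$, where $c_k$ is the number of cycles of length $k$ in $G$.
\end{enumerate}
\end{defn}

For $p\ge L^{100}/n$, the graph $G(n,p)$ is a.a.s.~pseudorandom with $d=np$. Indeed, (i) follows from Chernoff's inequality, (ii) from Theorem \ref{thm:matrix}, and (iii) from Markov's inequality, as $\EE c_k\le d^k/(2k)$. From now on $G$ is a fixed pseudorandom graph. By (ii), all $X,Y\subseteq V$ satisfy
\begin{equation}\label{eq:mixing}
\Big|e_G(X,Y)-\frac dn|X||Y|\Big|\le\gamma d\sqrt{|X||Y|}.
\end{equation}
In particular, any two sets of size greater than $\gamma n$ are joined by an edge.

A \emph{configuration} is a spanning subgraph of $G$ with maximum degree at most two and at least $n-2$ edges. It consists of cycles and at most two paths, where an isolated vertex counts as a path. Its \emph{ends} are the ends of these paths. It is a $2$-factor if there is no path, and we call it \emph{open} if there is exactly one. Two configurations are \emph{adjacent} if one is obtained from the other by adding an edge. An \emph{interval} of a configuration $F$ is the vertex set of a path contained in $F$.

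A \emph{link} of length $t$ from $u$ to $v$ in $F$ (possibly $u=v$) is a sequence
\[ u=x_0,\ y_1,x_1,\ y_2,x_2,\ \dots,\ y_t,x_t,\ y_{t+1}=v \]
whose \emph{joining edges} $x_{i-1}y_i$ belong to $G$ and whose \emph{cut edges} $y_ix_i$ belong to $F$. Repetitions are allowed. To \emph{insert} a link is to add its joining edges and delete its cut edges. If these edges are distinct and no joining edge is already present, this has the same effect on the degrees as adding an edge $uv$. A \emph{random link} is a uniformly chosen link of length $K$ between the given vertices. Its \emph{middle vertices} are $x_{m-1},y_m,x_m$, where $m=\lfloor K/2\rfloor$.

\begin{prop}\label{prop:count}
Let $F$ be a configuration, $u,v\in V$ and $K/4\le t\le K$. The number of links of length $t$ from $u$ to $v$ in $F$ is $(1+O(K\gamma))(2d)^td/n$. The number of walks with $K$ edges from $u$ to $v$ in $G$ is $(1+O(K\gamma))d^K/n$.
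\end{prop}

\begin{proof}
Let $W=A_GA_F/(2d)$, and let $w_i^u$ be the row of $W^i$ indexed by $u$. The row sums of $W$ are $1+O(\gamma)$, so $\|w_i^u\|_1=1+O(K\gamma)$ for $i\le K$. Since $\|A_F\|\le2$, we have
\[ \|w_{i+1}^u\|_2\le \|w_i^u\|_1/\sqrt n+\gamma\|w_i^u\|_2. \]
Hence $\|w_i^u\|_2\le 2/\sqrt n$ for $K/10\le i\le K$. Take $i=\lfloor t/2\rfloor$. The number of links is $(2d)^t\,w_i^uA_G(w_{t-i}^v)^{T}$, and the estimate follows from Definition \ref{def:pseudo}(ii). For walks, repeat the argument with $A_G/d$ in place of $W$.
\end{proof}

Thus, whatever the configuration, each outcome of a random link has probability $(1+O(K\gamma))\pi$, where $\pi=n/(d(2d)^K)$. We will often count backwards, starting from a $2$-factor $F^*$ which contains all the joining edges of a link. Suppose that the first and last joining edges $uy_1$ and $x_Kv$ are given. The sequence $y_1,x_1,\dots,y_K,x_K$ is a link of length $K-1$ in $F^*$. By Proposition \ref{prop:count}, the number of possibilities for it, multiplied by $\pi$, is
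\begin{equation}\label{eq:back}
\frac{1+O(K\gamma)}{2d}.
\end{equation}

The next proposition tells us when a random link is well spread out. The matrix $W$ is the one in the proof above.

\begin{prop}\label{prop:free}
Let $F$ be a configuration, $Z\subseteq V$, $r\ge4$ and $\theta>0$. Let $B$ be the set of vertices having more than $\theta d$ neighbors in some interval of at most $r$ vertices, and put $h(u)=\sum_{t=0}^K\sum_{x\in B}W^t(u,x)$. With probability at least
\[ 1-2h(u)-2h(v)-O\big(K(K+|Z|)\theta\big), \]
the $K$ cut edges of a random link from $u$ to $v$ are at distance more than $r$ in $F$ from one another and from $Z$. Moreover, each middle vertex takes any given value with probability $O(1/n)$.
\end{prop}

\begin{proof}
Expose the link from both ends, a step being a joining edge followed by a cut edge. By Proposition \ref{prop:count}, if $i+j\le 3K/4$, then any given outcome of the first $i$ steps from $u$ and the first $j$ steps from $v$ has probability at most $2(2d)^{-i-j}$. So with probability at least $1-2h(u)-2h(v)$, none of the first $3K/4$ steps from either end starts in $B$.

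A violation involves one or two cut edges, say with indices $i\le j$. It can be exposed in at most $2K/3+1$ steps. To do so, work from $u$ if $j\le 2K/3$, from $v$ if $i\ge K/3$, and from both ends otherwise. The joining edge of the last step must land within distance $r+1$ of a vertex of $Z$ or of the other cut edge. Each such obstacle gives a set covered by three intervals of at most $r$ vertices. So a step starting outside $B$ has at most $6\theta d$ offending outcomes for each obstacle. The union bound proves the first claim. The second follows by applying Proposition \ref{prop:count} to the two halves of the link.
\end{proof}

For a function $\varphi$ on configurations, let $\cE_{\rm conf}(\varphi)$ be the sum of $(\varphi(F)-\varphi(F'))^2$ over adjacent pairs. The following proposition is proved by the canonical paths of Jerrum and Sinclair \cite{JS}, with random pairings of edges as in \cite{CDG}.

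\begin{prop}\label{prop:JS}
For every $\varphi$ there is $c\in\RR$ such that $\sum_F(\varphi(F)-c)^2\le n^{O(1)}\cE_{\rm conf}(\varphi)$, where $F$ ranges over the $2$-factors of $G$.
\end{prop}

\begin{proof}
Let $N$ be the number of $2$-factors. In an open configuration, insert a random link between the ends. By Proposition \ref{prop:free} with $r=4$, $\theta=4/d$ and $Z$ the set of ends, the link is spread out and the result is a $2$-factor with probability $1-o(1)$. By \eqref{eq:back}, each $2$-factor receives total probability $O(n^2/d)$. Hence there are at most $n^2N$ open configurations.

Given $2$-factors $X$ and $Y$, choose at each vertex a uniformly random bijection between its edges in $X\setminus Y$ and its edges in $Y\setminus X$. This pairing splits $X\oplus Y$ into closed alternating trails. Using a fixed order on the edges, list the trails by their least edges, and traverse each one starting with an edge of $X$. We pass from $X$ to $Y$ by treating the trails in turn. For each trail we delete the first edge, then repeatedly delete the next edge of $X$ and add the edge of $Y$ preceding it, and finally add the last edge.

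This route has at most $2n$ steps. Each step is incident to an open configuration $Q=X\oplus D\oplus T$, where $D$ is the union of the completed trails and $T$ is an initial segment of the current trail which begins and ends with edges of $X$. Let $T'$ be $T$ without its first and last edges. Then $\bar Q=Y\oplus D\oplus T'$ is a configuration with at most one path.

Fix $Q$, $\bar Q$, and the first and last edges of $T$ with their directions. These determine $X\oplus Y$. Let $\nu$ be its number of vertices of degree four. At every vertex outside the two fixed edges, each pair consists of an edge in $Q$ and an edge not in $Q$. So there are $O(2^\nu)$ possible pairings. Each of them determines $D,T,X,Y$ and has probability $2^{-\nu}$. It follows that the expected number of routes through $Q$ is at most $n^{O(1)}N$. By the Cauchy--Schwarz inequality,
\[ \sum_{X,Y}(\varphi(X)-\varphi(Y))^2\le n^{O(1)}N\,\cE_{\rm conf}(\varphi). \]
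Take $c$ to be the average of $\varphi$ over the $2$-factors.
\end{proof}

\section{Rotations and long cycles}\label{sec:rotation}

A cycle is \emph{long} if it has at least $s$ vertices, and \emph{short} otherwise. Let $\cL$ be the set of $2$-factors whose cycles are all long. In this section we represent members of $\cL$ by Hamilton paths, and imitate the insertion of links by rotations.

Two devices come from work on the resilience of Hamiltonicity. As in Ben-Shimon, Krivelevich and Sudakov \cite{BKS} and Lee and Sudakov \cite{LS}, the auxiliary rotations are confined to a sparse subgraph. Here the purpose is to keep the number of paths that they can reach polynomial. As in \cite{KS,LS}, we divide paths into intervals, most of which survive the rotations intact.

\subsection{A sparse subgraph}

Put $d_0=L^{100}$ and $\mu=d_0b/(2n)$. Form $G_0$ by keeping each edge of $G$ independently with probability $q=d_0/d$. By Chernoff's inequality and Theorem \ref{thm:matrix}, a.a.s.~all degrees of $G_0$ lie between $d_0/2$ and $2d_0$, and all $X,Y\subseteq V$ satisfy
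\begin{equation}\label{eq:mixing0}
\Big|e_{G_0}(X,Y)-\frac {d_0}n|X||Y|\Big|\le2\gamma d_0\sqrt{|X||Y|}.
\end{equation}
We condition on this event. Any $j$ given edges then belong to $G_0$ with probability at most $2q^j$.

Let $x$ be an end of an open configuration $Q$, and let $xy\in G\setminus Q$ and $yx'\in Q$. Replacing $yx'$ by $xy$ is a \emph{move} at $x$ with pivot $y$. The result is an open configuration with an end at $x'$. The move is \emph{cheap} if $xy\in G_0$. A \emph{jump} replaces any edge by any other edge, provided that the result is an open configuration. For a constant $t\ge1$, we say that $Q'$ is \emph{$t$-near} $Q$ if it can be obtained from $Q$ by at most $tK$ cheap moves and at most $t$ jumps, in any order. Given $f:\Omega\to\RR$, let $\Delta_t(Q)$ be the sum of those terms of $\cE(f)$ in which both paths are $t$-near $Q$.

\begin{lem}\label{lem:near}
\begin{enumerate}[(i)]
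\item If $H$ and $H'$ are joined by a sequence of rotations in which all paths are $t$-near $Q$, then $(f(H)-f(H'))^2\le n^{O(t)}\Delta_t(Q)$.
\item For every $Q'$, the expected number of $Q$ such that $Q'$ is $t$-near $Q$ is at most $n^{O(t)}$. In particular, $\EE\sum_Q\Delta_t(Q)\le n^{O(t)}\cE(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
An open configuration admits at most $8d_0$ cheap moves and at most $n^4$ jumps. So at most $n^{O(t)}$ paths are $t$-near $Q$. Removing repetitions from the sequence and applying the Cauchy--Schwarz inequality gives (i).

For (ii), undo the operations one at a time. To undo a cheap move we choose an end $x'$, a neighbor $y$ of $x'$ in $G$, and an edge $yx$ of the current configuration, which is required to lie in $G_0$. There are at most $2tK$ choices of $y$ on edges already required to lie in $G_0$. Each of the at most $2d$ other choices imposes a new requirement and contributes a factor $q$. The expectation is therefore at most $n^{O(t)}(8tK+8d_0)^{tK}=n^{O(t)}$.
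\end{proof}

For each $F\in\Omega\cup\cL$, fix a partition of its components into subpaths with between $b$ and $2b$ vertices, called \emph{blocks}. Given $U\subseteq V$, a vertex is \emph{usable} if it is an interior vertex of its block, and it and both its neighbors in $F$ lie in $U$.

\begin{lem}\label{lem:core}
For every $F\in\Omega\cup\cL$ there is a set $U=U_F$ with $|V\setminus U|\le b/100$ such that each $u\in U$ has at least $\mu$ usable $G_0$-neighbors in every block.
\end{lem}

\begin{proof}
Start with $U=V$ and remove violating vertices one at a time. Suppose that $b/100$ vertices have been removed. In each block the set $Y$ of usable vertices still has size at least $0.9b$. Let $X$ be the set of vertices with fewer than $\mu$ neighbors in $Y$ in the graph $G_0$. As $\mu\le0.6d_0|Y|/n$, inequality \eqref{eq:mixing0} gives $|X|=O(\gamma^2n^2/b)$. Every removed vertex belongs to the set $X$ of some block. So there are $O(\gamma^2n^3/b^2)=o(b)$ removed vertices, a contradiction.
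\end{proof}

We fix such sets $U_F$ for each outcome of $G_0$. Call a Hamilton path \emph{closable} if its ends are adjacent in $G$. The next lemma is a version of the standard rotation argument (compare \cite{Posa,KS}).

\begin{lem}\label{lem:close}
For all $f:\Omega\to\RR$ and $c\in\RR$,
\[ \sum_{H\in\Omega}(f(H)-c)^2\le n^{O(1)}\Big(\sum_{H\text{ closable}}(f(H)-c)^2+\cE(f)\Big). \]
\end{lem}

\begin{proof}
We show that every $H\in\Omega$ can be made closable by at most $4K$ cheap rotations. The inequality then follows from Lemma \ref{lem:near} by averaging over $G_0$.

Let $P$ be a Hamilton path with an end $x$. Let $Y,U$ be sets such that $U$ contains $x$ and all the $P$-neighbors of vertices of $Y$, and each vertex of $U$ has at least $\mu$ neighbors in $Y$ in the graph $G_0$. Keep the other end fixed, and allow only cheap rotations which have their pivot in $Y$ and delete an edge of $P$. Let $X_i\subseteq U$ be the set of ends reachable from $x$ by at most $i$ such rotations. We claim that $|X_K|\ge b/20$.

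Let $N$ be the set of $G_0$-neighbors of $X_i$ in $Y$. Since $e_{G_0}(X_i,N)\ge\mu|X_i|$, inequality \eqref{eq:mixing0} gives $|N|\ge\min\{b/4,L^{29}|X_i|\}$. Every edge deleted so far has an endpoint in $X_i$. So if $y\in N$ is neither in $X_i$ nor adjacent to $X_i$ in $P$, then its edges in $P$ are intact, and using it as a pivot turns one of its $P$-neighbors into an end. Thus $|X_{i+1}|\ge(|N|-3|X_i|)/2$. As long as $|X_i|<b/20$, this is at least $\min\{b/20,L|X_i|\}$, which proves the claim.

Apply the claim with $Y=U=V$ to each end of $H$ in turn. After at most $2K$ rotations we have a path $P$ with both ends in $U_H$. At least two blocks of $H$ are still subpaths of $P$. Now apply the claim with $U=U_H$. For the first end, let $Y$ be the set of usable vertices of the earlier block, and for the second end, that of the later block. The two families of rotations rearrange disjoint parts of $P$, so they can be combined freely. Each gives at least $b/20$ ends, and by \eqref{eq:mixing} there is an edge between these two sets of ends.
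\end{proof}

\subsection{Threading}

There are three kinds of moves. An \emph{entry} has its pivot on a cycle, and absorbs that cycle into the path. A \emph{neutral} move is a rotation of the path, and leaves the cycles unchanged. Every other move creates a cycle and is the reverse of an entry.

\begin{defn}
Let $Q$ be a $2$-factor or an open configuration with distinct ends, and let $U\subseteq V$. A \emph{gate} is a vertex on a cycle of $Q$ which lies in $U$ together with both its neighbors on that cycle. We say that $U$ \emph{serves} $Q$ if it contains the ends of $Q$, and each $u\in U$ is adjacent in $G_0$ to at least $\mu$ gates on every cycle of $Q$. If $Q$ is open, a \emph{$U$-entry} is a cheap entry whose pivot is a gate, and a \emph{$U$-threading} of $Q$ is a Hamilton path obtained from $Q$ by a sequence of $U$-entries.
\end{defn}

If $U$ serves $Q$, then it still does so after a $U$-entry. Hence threadings exist, and all the entries can be made at whichever end we like.

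\begin{lem}\label{lem:thread}
Let $U$ serve $Q$, and let $k$ be the number of cycles of $Q$.
\begin{enumerate}[(i)]
\item If $Q$ is open, then any two of its $U$-threadings are joined by rotations, through paths obtainable from $Q$ by at most $2k$ cheap moves.
\item If $Q'$ is obtained from $Q$ by a move and is also served by $U$, then the $U$-threadings of $Q$ and $Q'$ are joined by rotations, through paths obtainable from $Q$ by $O(k+1)$ cheap moves and $O(1)$ jumps.
\item If $Q$ is a $2$-factor and $e,e'\in Q$ have all their endpoints in $U$, then the $U$-threadings of $Q-e$ and $Q-e'$ are joined by rotations, through paths obtainable from $Q-e$ by $O(k)$ cheap moves and $O(1)$ jumps.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with two observations. First, suppose that two configurations served by $U$ differ by a neutral move. Thread both from the other end, using the same entries. The two resulting paths differ by one rotation.

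Second, let $x,z$ be the ends of $Q$. Let $\alpha$ be an entry at $x$ with pivot $y$ which deletes $yx'$, and let $w$ be a vertex of the same cycle at distance at least two from $y$. Write this cycle as $x'\cdots ww'\cdots y$. If $zw\in G$, let $\beta$ be the entry at $z$ with pivot $w$ which deletes $ww'$. The paths produced by $\alpha$ and by $\beta$ are
\[ x'\cdots w\,w'\cdots y\,x\cdots z\qquad\text{and}\qquad x\cdots z\,w\cdots x'\,y\cdots w'. \]
Each is one neutral move away from the path $x'\cdots w\,z\cdots x\,y\cdots w'$, in which both replacements have been made. We call this the \emph{square} on $\alpha$ and $\beta$.

(i) We use induction on $k$, the case $k=0$ being trivial. The induction follows the pattern of the Morse lemma of Bestvina and Brady \cite{BB}. All threadings which begin with a given $U$-entry are joined in the required way, by the induction hypothesis. Call two $U$-entries of $Q$ equivalent if their threadings are joined in the required way.

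Two entries with the same end and pivot give configurations which differ by a neutral move at that pivot. So they are equivalent by the first observation. Two entries at different ends and into different cycles commute, so they have a threading in common. Now take two entries at different ends into the same cycle, with pivots at distance at least two. After changing the deleted edge of one of them if necessary, they form a square. Its fourth corner is served by $U$, has $k-1$ cycles, and is two cheap moves from $Q$. So these entries are equivalent, by the first observation and the induction hypothesis.

Since $\mu>6$, any two $U$-entries at one end are equivalent to a common $U$-entry at the other end. Hence all $U$-entries are equivalent.

(ii) For a neutral move, use the first observation and (i). For an entry $\alpha$, choose a $U$-entry $\beta$ at the other end which forms a square with $\alpha$. All four corners are served by $U$, and the threadings of the corner produced by $\beta$ are threadings of $Q$. Now apply the neutral case twice. For the reverse of an entry, exchange the roles of $Q$ and $Q'$.

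(iii) If $k=1$, then deleting either of two consecutive edges of $Q$ gives paths which differ by a rotation. So we can slide the missing edge from $e$ to $e'$.

Let $k\ge2$. Call two edges of $Q$ inside $U$ equivalent if the corresponding threadings are joined in the required way. Suppose that such edges $e_1\ni u$ and $e_2\ni v$ lie on different cycles and that $uv\in G$. Then $Q-e_1-e_2+uv$ is served by $U$ and is one move from both $Q-e_1$ and $Q-e_2$. So $e_1$ and $e_2$ are equivalent by (ii).

Fix two cycles $C_1,C_2$. For an equivalence class, let $X_i$ be the set of gates on $C_i$ incident to an edge of the class. By the preceding paragraph both sets are nonempty, and each vertex of either set has at least $\mu$ neighbors in the other in the graph $G_0$. Thus $e_{G_0}(X_1,X_2)\ge\mu\max\{|X_1|,|X_2|\}$, and \eqref{eq:mixing0} gives $|X_1|,|X_2|\ge b/4$. By \eqref{eq:mixing}, the set $X_1$ of one class is joined by an edge to the set $X_2$ of any other. So there is only one class.
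\end{proof}

\subsection{Switches}

\begin{defn}\label{def:switch}
A \emph{switch} for $F\in\cL$ is a closed trail $S=(z,x_0,y_1,x_1,\dots,y_\ell,x_\ell,z)$ whose \emph{deleted} edges $zx_0$ and $y_ix_i$ lie in $F$, and whose other, \emph{added}, edges lie in $G\setminus F$. Write $|S|=\ell+1$ for the number of added edges. We require that $|S|\le5K$ and that
\begin{enumerate}[(i)]
\item once the deleted edges are removed from $F$, every added edge has an endpoint which is an end of a path component with at least $s$ vertices, and
\item $z,x_0,x_\ell\in U_F$, and the trail passes through $z$ only once.
\end{enumerate}
\end{defn}

By (i), we have $F\oplus S\in\cL$. We now come to the main lemma of this section. In it and in the rest of the paper, $\kappa\ge5$ is an integer constant, and \emph{exponents written as $O(1)$ do not depend on $\kappa$}.

\begin{lem}\label{lem:long}
For every $\kappa$ there is a constant $C_\kappa$ with the following property. Suppose that $f:\Omega\to\RR$ satisfies $\sum f(H)=0$, $\sum f(H)^2=1$ and $\cE(f)\le n^{-C_\kappa}$. Then there are an outcome of $G_0$ and a function $g:\cL\to\RR$ such that
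\begin{enumerate}[(a)]
\item $\sum_{F\in\cL}g(F)^2\le n^3$,
\item $\cE_{\rm sw}(g):=\sum_{F\in\cL}\sum_S d^{-|S|}(g(F)-g(F\oplus S))^2\le n^{O(1)-\kappa}$, where $S$ ranges over the switches for $F$, and
\item $\sum_{F\in\cL}(g(F)-c)^2\ge n^{-O(1)}$ for every $c\in\RR$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $U_F$ serves $F$, since every cycle of $F$ contains a block. Fix an edge $e_F\in F$ inside $U_F$ and a $U_F$-threading $T_F$ of $F-e_F$. Put $g(F)=f(T_F)$ if $F$ has at most $3\kappa K$ cycles, and $g(F)=0$ otherwise. Let $t$ be a sufficiently large constant multiple of $\kappa$, and write $\Delta=\Delta_t$.

\step{1}{The size of $g$}

Let $F\in\cL$ have $k+1$ cycles. Choose a random threading $T$ of $F-e_F$ as follows. Order its $k$ cycles uniformly at random as $C_1,\dots,C_k$, and enter them in this order, always at the same end. Choose each pivot uniformly among the usable $G_0$-neighbors of the current end on $C_i$. There are at least $\mu|C_i|/(2b)=d_0|C_i|/(4n)$ of these. So each outcome has probability at most $\frac1{k!}\prod_i\frac{4n}{d_0|C_i|}$.

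Fix $H\in\Omega$. If $T=H$, then for one of the two orientations $v_1\cdots v_n$ of $H$ there are indices $j_0<j_1<\dots<j_k=n$ such that $C_i$ is the cycle $v_{j_{i-1}+1}\cdots v_{j_i}$. These indices determine $F$, and the $k$ edges $v_{j_{i-1}}v_{j_{i-1}+1}$ must lie in $G_0$. Define a matrix $M$ by $M(i,j)=\frac n{d(j-i+1)}$ if $v_iv_j\in G$ and $j-i+1\ge s$, and $M(i,j)=0$ otherwise. Sum $\PP(T=H)$ over $F$ and average over $G_0$. Each orientation contributes at most
\[ \frac{2\cdot4^k}{k!}\sum_{j_0,\dots,j_{k-1}}\ \prod_{i=1}^kM(j_{i-1}+1,j_i)\ \le\ \frac{2n(4\|M\|)^k}{k!}. \]

To bound $\|M\|$, consider the entries with $r\le j-i+1<2r$, for $r=s,2s,4s,\dots$. They are covered by $O(1)$ diagonals of $r\times r$ submatrices, and are at most $n/(dr)$ times the corresponding entries of $A_G$. Every $r\times r$ submatrix of $A_G$ has norm at most $dr/n+\gamma d\le2dr/n$. So each value of $r$ contributes $O(1)$, and $\|M\|=O(\log(n/s))=O(\log L)$.

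By Lemmas \ref{lem:near} and \ref{lem:thread}(i), we always have $g(F)^2\le2f(T)^2+n^{O(t)}\Delta(F-e_F)$. Moreover,
\[ \sum_{k\ge0}\frac{O(\log L)^k}{k!}\le L^{O(1)}\qquad\text{and}\qquad\sum_{k\ge2\kappa K-1}\frac{O(\log L)^k}{k!}\le n^{-1.5\kappa}. \]
Let $\cL'$ consist of the members of $\cL$ with at least $2\kappa K$ cycles. For $C_\kappa$ large enough we conclude that
\begin{equation}\label{eq:size}
\EE\sum_{F\in\cL}g(F)^2\le n^2\qquad\text{and}\qquad\EE\sum_{F\in\cL'}g(F)^2\le n^{-\kappa}.
\end{equation}

\step{2}{Performing a switch by rotations}

Let $S$ be a switch for $F$, and suppose that both $F$ and $F'=F\oplus S$ have at most $3\kappa K$ cycles. Put $F_0=F-zx_0$ and $F_i=F_{i-1}+x_{i-1}y_i-y_ix_i$, so that $F_\ell=F'-x_\ell z$. We will join $T_F$ to $T_{F'}$ by rotations, through paths each of which is $t$-near some $F_i$. One end of the path follows $S$. The other end, which starts at $z$, is the \emph{helper}. Its job is to turn each move of the first end into a rotation.

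We first reserve some blocks of $F$. For each $1\le i\le\ell$, Definition \ref{def:switch}(i) gives a path component with at least $s$ vertices ending at $x_{i-1}$ or at $y_i$. Reserve a block $B_i$ which lies, together with its two neighboring blocks, among the $20b$ vertices of this component that follow that end. Also reserve one block on each cycle of $F$, at distance more than $30b$ from all vertices of $S$. This is possible since $s\gg Kb$. An end of such a component meets only one added edge. Hence the reserved blocks are distinct, no two are neighbors, and neither they nor their neighbors meet $S$. Also, no reserved block lies between $B_i$ and the end used to choose it. Every move of the helper will be cheap, with a usable pivot in a reserved block that it has not used before. In particular, the helper stays in $U_F$.

The helper begins by entering each cycle of $F_0$ through the block reserved for that cycle. This gives a threading of $F_0$, which is joined to $T_F$ by Lemma \ref{lem:thread}(iii).

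Suppose that the current Hamilton path is $F_{i-1}$, modified by the moves of the helper so far. Read it from its end $x_{i-1}$. If $x_i$ precedes $y_i$, then replacing $y_ix_i$ by $x_{i-1}y_i$ is a rotation. Suppose instead that $x_i$ follows $y_i$. The stretch of $F$ from $x_{i-1}$ or $y_i$ through $B_i$ is intact, so it either begins the path or immediately precedes $y_i$. In both cases $B_i$ lies between $x_{i-1}$ and $y_i$. Let the helper rotate with a pivot in $B_i$. This reverses the part of the path after the pivot. Now $x_i$ precedes $y_i$, and we make the desired rotation.

After $\ell$ rounds we have a Hamilton path obtained from $F_\ell$ by $m\le4\kappa K$ moves of the helper. These moves involve no edge of $S$. So we may apply only the first $j$ of them to $F_\ell$, and obtain an open configuration $Q_j$. It has at most $m$ cycles, since $Q_m$ has none, and its ends are distinct and lie in $U_F$.

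We claim that every cycle of $Q_j$ contains a block of $F$ as a subpath. If the cycle uses an edge added by the helper, then it continues from the pivot of that move through a neighboring block. If not, then it is a cycle of $F_\ell$. So either it is a cycle of $F$, or it contains one of the components in Definition \ref{def:switch}(i). This proves the claim, and the same reasoning applies to $F'$. Hence $U_F$ serves $F'$ and every $Q_j$.

By Lemma \ref{lem:thread}(ii), we can pass from $Q_m$ to threadings of $Q_{m-1},\dots,Q_0=F_\ell$ in turn. Finally, Lemma \ref{lem:thread}(iii) with the set $U_F\cup U_{F'}$, which also serves $F'$, takes us to $T_{F'}$. Lemma \ref{lem:near}(i) now gives
\begin{equation}\label{eq:simulate}
(g(F)-g(F'))^2\le n^{O(t)}\sum_{i=0}^\ell\Delta(F_i).
\end{equation}

\step{3}{Summing over the switches}

Given $F$ or $F\oplus S$, there are at most $n(4d)^{j}$ switches with $|S|=j$. Given $i$ and $F_i$ instead, there are at most $n^3(4d)^{j}$ choices of $(F,S)$, because $j-1$ of the $2j$ edges of $S$ belong to $F_i$. In either case the weights $d^{-|S|}$ add up to at most $n^{O(1)}$.

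If exactly one of $F$ and $F\oplus S$ has more than $3\kappa K$ cycles, then the other lies in $\cL'$, since a switch changes the number of cycles by at most $5K$. Together with \eqref{eq:simulate}, this shows that
\[ \cE_{\rm sw}(g)\le n^{O(t)}\sum_Q\Delta(Q)+n^{O(1)}\sum_{F\in\cL'}g(F)^2. \]
By Lemma \ref{lem:near}(ii), \eqref{eq:size} and Markov's inequality, (a) and (b) hold for some outcome of $G_0$ if $C_\kappa$ is large enough.

It remains to prove (c). A closable path $H$ lies in a unique Hamilton cycle $F$, and is joined to $T_F$ by sliding the missing edge around $F$. Each cycle $F$ arises from $n$ paths, and different cycles use different rotations. So by Lemma \ref{lem:close},
\[ 1\le\sum_{H\in\Omega}(f(H)-c)^2\le n^{O(1)}\Big(\sum_{F\in\cL}(g(F)-c)^2+\cE(f)\Big). \]
For large $C_\kappa$ this gives (c).
\end{proof}

\section{Crowding and short cycles}\label{sec:short}

In this section we fix the function $g$ and the sets $U_F$ provided by Lemma \ref{lem:long}. Our goal is to extend $g$ to all configurations, by breaking their short cycles with random links. Inserting a link may create new short cycles if its cut edges are close together, so we first deal with the configurations in which this is likely.

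\subsection{Crowding}

\begin{defn}
A configuration is \emph{$\theta$-crowded} if some vertex has more than $\theta d$ neighbors in an interval of at most $s$ vertices.
\end{defn}

\begin{lem}\label{lem:crowd}
The sum of $g(F)^2$ over all $L^{-15}$-crowded $F\in\cL$ is at most $n^{O(1)-\kappa}$.
\end{lem}

\begin{proof}
Put $\theta=L^{-15}$ and $k=\kappa K$. Let $F\in\cL$ be $\theta$-crowded, and orient its cycles. We will cut an offending interval in $k$ places. The interval has to be chosen with care, so that links starting in it are unlikely to meet further crowding.

\step{1}{Choosing an interval}

Let $B\ne\emptyset$ and $h$ be as in Proposition \ref{prop:free}, with $r=s$. Partition the cycles of $F$ into at most $n/s$ intervals with between $s$ and $2s$ vertices. Each vertex of $B$ has more than $\theta d/2$ neighbors in one of them. By \eqref{eq:mixing}, each interval accounts for $O(\gamma^2s/\theta^2)$ such vertices. So $|B|=O(nL^{-50})$.

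Call an edge of $F$ \emph{bad} if it has an endpoint $w$ with $h(w)>1/10$. The column sums of $W$ are at most $1+\gamma$, so $\sum_wh(w)=O(K|B|)$ and there are $O(K|B|)$ bad edges. Let $B'$ be the set of vertices at which there starts a directed path of $F$ with more than half of its edges bad. Choose one such path for each vertex of $B'$, and pass to a minimal subfamily covering the same edges. It covers no edge more than twice. Hence $|B'|$ is at most four times the number of bad edges. By \eqref{eq:mixing},
\[ e_G(B,B')\le d|B|\cdot O(KL^{-50}+\gamma\sqrt K)<\theta d|B|/2. \]
So some $u\in B$ has fewer than $\theta d/2$ neighbors in $B'$. Fix such a vertex, and an interval $I$ of at most $s$ vertices which contains at least $\theta d/2$ neighbors of $u$ outside $B'$.

\step{2}{Cutting the interval}

Divide these neighbors into $k+1$ groups which are consecutive along $I$, each of size at least $dL^{-16}$. Choose $v_0,\dots,v_k$ uniformly, one from each group. Let $r_i$ be the number of edges of $I$ between $v_{i-1}$ and $v_i$. At least $r_i/2$ of them are not bad. Choose one of these uniformly, and call it $w_iw_i'$.

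Put $F^{(0)}=F$. For $i=1,\dots,k$, obtain $F^{(i)}$ from $F^{(i-1)}$ by deleting $w_iw_i'$ and inserting a random link from $w_i$ to $w_i'$ in $F$, conditioned on two events. The first is that its cut edges are at distance more than $s$ in $F$ from one another, from all earlier cut edges, and from all the $w_j$ and $w_j'$. The second is that its middle vertices lie in $U_{F^{(i-1)}}$. By Proposition \ref{prop:free}, both hold with probability at least $1/2$.

The cut edges avoid $I$, and each joining edge meets a cut edge. So the passage from $F^{(i-1)}$ to $F^{(i)}$ is a switch $S$, in which the middle vertices play the roles of $x_\ell,z,x_0$. Given the previous choices, each outcome of $S$ has probability at most $3\pi\le nd^{-|S|}$.

\step{3}{Counting backwards}

We claim that for every $F^*\in\cL$ and $0\le j\le k$,
\begin{equation}\label{eq:crowdload}
\sum_{F}\PP(F^{(j)}=F^*)\le n^2L^{-j},
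\end{equation}
where $F$ ranges over the $\theta$-crowded members of $\cL$. There are at most $n^2$ choices for $u$ and $v_0$. We then list the random choices for $i=1,\dots,j$, weighting each by an upper bound on its probability. Together with $F^*$ they determine $F$.

The vertex $v_i$ is a neighbor of $u$, so it contributes a factor of at most $2d\cdot L^{16}/d=2L^{16}$. Let $r\le2s$ be the power of two with $r/2<r_i\le r$. In $F^*$, the vertex $w_i$ is within distance $r$ of $v_{i-1}$, and $w_i'$ is within distance $r$ of $v_i$. By \eqref{eq:mixing} there are $O(dr^2/n+\gamma dr)$ choices for the edge $w_iw_i'$, each of probability at most $4/r$. By \eqref{eq:back}, the link contributes $O(1/d)$. Summing over $r$, we find that the index $i$ contributes
\[ O\big(L^{16}(s/n+\gamma L)\big)\le 1/L. \]
This proves \eqref{eq:crowdload}.

Finally,
\[ g(F)^2\le2\,\EE\, g(F^{(k)})^2+2k\sum_{j=1}^k\EE\big(g(F^{(j-1)})-g(F^{(j)})\big)^2. \]
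By \eqref{eq:crowdload} and the last sentence of Step 2, the sum of this over $F$ is at most
\[ 2n^{2-\kappa}\sum_{F^*\in\cL}g(F^*)^2+n^{O(1)}\cE_{\rm sw}(g). \]
Parts (a) and (b) of Lemma \ref{lem:long} complete the proof.
\end{proof}

\subsection{Short cycles}

A $2$-factor may well have on the order of $\log n$ short cycles, so we can afford to lose only a constant factor for each. Cutting a cycle once is too costly, because the resulting $2$-factor may have many short chords. We cut $K$ consecutive edges instead. The number of ways to restore them is then known precisely from Proposition \ref{prop:count}.

\begin{lem}\label{lem:short}
There is a function $\varphi$ on configurations such that $\cE_{\rm conf}(\varphi)\le n^{O(1)-\kappa}$ and $\sum_{F\in\cL}(\varphi(F)-g(F))^2\le n^{O(1)-\kappa}$.
\end{lem}

\begin{proof}
Put $k_1=\lceil L^2\rceil$. Let $\cD$ be the set of configurations which have at most $k_1$ short cycles and are not $L^{-10}$-crowded.

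\step{1}{The definition of $\varphi$}

A random \emph{completion} $X$ of $F\in\cD$ consists of the following independent choices. On each short cycle $C$ choose a uniformly random \emph{arc} of $\min\{|C|,K\}$ consecutive edges. For each edge of each arc, choose a random link between its endpoints. For each path of $F$, choose a random link between its ends. Let $F^X$ be obtained by deleting the arcs and inserting all the links.

Call $X$ \emph{good} if all the cut edges are at distance more than $s$ in $F$ from one another, from the ends and from the short cycles. There are at most $L^3$ links. Apply Proposition \ref{prop:free} to them in turn, with $r=s$, $\theta=L^{-10}$ and $B=\emptyset$. The set $Z$ consists of the ends, one vertex of each short cycle, and the endpoints of the earlier cut edges, so $|Z|\le L^4$. It follows that $X$ is good with probability $1-o(1)$. In that case $F^X\in\cL$, since every short cycle has been broken, and every joining edge is attached to an intact path of at least $s$ vertices.

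Let $\xi_F$ be the random variable equal to $g(F^X)$ if $X$ is good and to $0$ otherwise. Let $\varphi(F)$ be a median of $\xi_F$, and put $\varphi=0$ outside $\cD$. Then
\begin{equation}\label{eq:median}
\varphi(F)^2\le2\,\EE\,\xi_F^2\qquad\text{for }F\in\cD.
\end{equation}
We have $\varphi=g$ on $\cL\cap\cD$, and all members of $\cL\setminus\cD$ are $L^{-15}$-crowded. So the second assertion follows from Lemma \ref{lem:crowd}.

\step{2}{Comparing adjacent configurations}

Let $F$ and $F'=F+e$ belong to $\cD$, and let $X$ and $X'$ be independent completions of $F$ and $F'$. We pass from $F^X$ to $F'^{X'}$ by the following operations.
\begin{enumerate}[(1)]
\item Treat the short cycles of $F$ one at a time, in a fixed order. Go along the $X'$-arc of the cycle, replacing each edge (or its $X$-link, if it has one) by its $X'$-link. Then go along the rest of the $X$-arc, replacing each link by its edge.
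\item If $e$ lies on a short cycle of $F'$, go along the arc of this cycle, replacing each edge other than $e$ by its $X'$-link.
\item Replace the $X$-links of the paths of $F$ by the $X'$-link of the path of $F'$, if there is one, and by $e$ (or its $X'$-link, if it has one). This is a single operation if $e$ joins two different paths. Otherwise it is one operation for each path of $F$.
\end{enumerate}
There are at most $L^3$ operations. Call the graphs in this sequence \emph{hybrids}. Read in the appropriate direction, each operation inserts one or two links and withdraws one or two edges or links. The edges that it changes form a closed alternating trail with at most $5K$ added edges. We always read an operation in this direction.

As in Step 1, with probability $1-o(1)$ all the cut edges of $X$ and $X'$ are at distance more than $s$ in $F$ from one another, from the ends of $F$ and from the short cycles of $F'$. Then every hybrid lies in $\cL$, because it misses an edge of each short cycle of $F'$, and every operation satisfies Definition \ref{def:switch}(i). Given the arcs, the hybrid $F^*$ into which a link is inserted depends only on the other links. So by Proposition \ref{prop:free}, the middle vertices of this link lie in $U_{F^*}$ except with probability $O(b/n)$. Hence with probability $1-o(1)$, the cut edges are spread out as above and all the operations are switches. Call this event $\mathcal A$.

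Suppose that $\varphi(F)\ge\varphi(F')$, the other case being symmetric. With probability at least $1/4$ we have both $\xi_F\ge\varphi(F)$ and $\xi_{F'}\le\varphi(F')$. Therefore
\begin{equation}\label{eq:hybrid}
(\varphi(F)-\varphi(F'))^2\le5\,\EE\big[\mathbf 1_{\mathcal A}(\xi_F-\xi_{F'})^2\big]\le5L^3\,\EE\Big[\mathbf 1_{\mathcal A}\sum\big(g(F^*)-g(F^*\oplus S)\big)^2\Big],
\end{equation}
where the sum is over the operations $(F^*,S)$.

\step{3}{Counting backwards}

Fix $F^*\in\cL$. Fix also a position in the sequence, specified by the phase, the index of the cycle being treated, and the number of operations already made on that cycle or in that phase. We claim that
\begin{equation}\label{eq:load}
\sum_{F,e}\PP(\mathcal A\text{ holds and the hybrid at this position is }F^*)\le n^{O(1)}.
\end{equation}
We list the links present in the hybrid and the edges that they replace, weighting each possibility by an upper bound on its probability. Together with $e$ and $F^*$, these data determine $F$.

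Call a link \emph{exceptional} if it belongs to a path, to the cycle being treated, or to a short cycle through $e$. There are $n^{O(1)}$ choices for $e$ and for the ends of the paths. The edges replaced by exceptional links form at most two trails in $G$, of total length $j\le2K$. So there are at most $n^{O(1)}(2d)^j$ choices for them. Each link has at most four choices for its first and last joining edges, so by \eqref{eq:back} it contributes $O(1/d)$. The total weight of the exceptional data is therefore at most $n^{O(1)}2^{O(K)}=n^{O(1)}$.

On every other short cycle, exactly one arc has been replaced. We bound the total weight of the data for one such cycle, according to its length $\lambda$.

If $\lambda\le K$, there are $c_\lambda$ choices for the cycle. At each of its vertices, the two edges of $F^*$ can be assigned to the two links in two ways. By \eqref{eq:back}, the weight is at most
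\[ (1+o(1))\,c_\lambda2^\lambda(2d)^{-\lambda}\le2c_\lambda d^{-\lambda}. \]

If $K<\lambda<s$, the rest of the cycle is a path with $\lambda-K$ edges in $F^*$, and there are $n$ such paths. The arc is a walk with $K$ edges between the ends of this path, and it was chosen with probability $1/\lambda$. There are two assignments at each of its $K-1$ interior vertices, and one at each of its ends. By Proposition \ref{prop:count} and \eqref{eq:back}, the weight is at most
\[ (1+o(1))\,n\cdot\frac{d^K}n\cdot\frac1\lambda\cdot2^{K-1}(2d)^{-K}\le\frac1\lambda. \]

By Definition \ref{def:pseudo}(iii), the sum over all $\lambda$ is at most $3L$. The cycles form an unordered family, so $j$ of them contribute at most $(3L)^j/j!$. Summing over $j$ gives $e^{3L}=n^3$, which proves \eqref{eq:load}.

We need two variants of this count. First, suppose that we prescribe $j\le2$ of the links present in the hybrid. Each of them contributes at most $2\pi$ in place of \eqref{eq:back}, so the bound becomes $n^{O(1)}d^{-jK}$. A switch $S$ determines its withdrawn and inserted links up to $n^{O(1)}$ choices. A withdrawn link accounts for $K$ added edges. An inserted link accounts for $K+1$ added edges, and has probability at most $nd^{-K-1}$ given the other choices. So the probability that $(F^*,S)$ occurs in \eqref{eq:hybrid}, summed over $F$ and $e$, is at most $n^{O(1)}d^{-|S|}$. Hence the adjacent pairs inside $\cD$ contribute at most $n^{O(1)}\cE_{\rm sw}(g)\le n^{O(1)-\kappa}$ to $\cE_{\rm conf}(\varphi)$.

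Second, for a single completion the same count gives, for every $j$,
\begin{equation}\label{eq:load2}
\sum_{\substack{F\in\cD\text{ with exactly}\\ j\text{ short cycles}}}\PP(X\text{ is good and }F^X=F^*)\le n^{O(1)}\frac{(3L)^j}{j!}.
\end{equation}

\step{4}{The boundary of $\cD$}

A configuration is adjacent to at most $n^2$ others. So it remains to bound the sum of $\varphi(F)^2$ over those $F\in\cD$ which are adjacent to some $F'\notin\cD$. For such a pair, either $F$ has exactly $k_1$ short cycles, or $F'$ is $L^{-10}$-crowded.

In the first case, \eqref{eq:median}, \eqref{eq:load2} and Lemma \ref{lem:long}(a) bound the sum by $n^{O(1)}(3L)^{k_1}/k_1!\le n^{-\kappa}$. In the second case, let $X$ be good. Fewer than $L^4$ edges of $F'$ are missing from $F^X$, so every interval of $F'$ is a union of at most $L^4$ intervals of $F^X$. Hence $F^X$ is $L^{-15}$-crowded. By \eqref{eq:median}, \eqref{eq:load2} and Lemma \ref{lem:crowd}, the sum is at most $n^{O(1)-\kappa}$.
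\end{proof}

\section{Proof of the main theorem}

All that remains is to compare the lower bound in Lemma \ref{lem:long}(c) with the upper bound given by canonical paths.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $G=G(n,p)$ is pseudorandom. Let $\kappa$ be a large constant. Suppose that some $f:\Omega\to\RR$ satisfies $\sum f(H)=0$, $\sum f(H)^2=1$ and $\cE(f)\le n^{-C_\kappa}$. Let $g$ and $\varphi$ be given by Lemmas \ref{lem:long} and \ref{lem:short}, and let $c$ be given by Proposition \ref{prop:JS}. Then
\[ n^{-O(1)}\le\sum_{F\in\cL}(g(F)-c)^2\le2\sum_{F\in\cL}(g(F)-\varphi(F))^2+2\sum_{F\in\cL}(\varphi(F)-c)^2\le n^{O(1)-\kappa}. \]
The implicit constants do not depend on $\kappa$, so this is a contradiction when $\kappa$ is a sufficiently large absolute constant.

Thus $\cE(f)\ge n^{-C_\kappa}\sum f(H)^2$ whenever $\sum f(H)=0$. The chain performs each rotation with probability $1/(4n)$, so its spectral gap is at least $n^{-C_\kappa}/(4n)\ge n^{-C}$, where $C=C_\kappa+2$. The chain is lazy and symmetric, so its distance from the uniform distribution after $\tau$ steps is at most $\sqrt{|\Omega|}\,e^{-\tau n^{-C}}$. Since $|\Omega|\le n!$, the second assertion follows.
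\end{proof}

\section{Concluding remarks}

We have shown that random rotations sample a Hamilton path of $G(n,p)$ in polynomial time as soon as $np$ exceeds a fixed power of $\log n$. They also sample Hamilton cycles. Lemma \ref{lem:close} with $f=1$ and $c=0$ shows that a proportion $n^{-O(1)}$ of the Hamilton paths are closable, and every Hamilton cycle contains exactly $n$ of them. So it suffices to draw paths until a closable one appears.

The only properties of $G$ that we used are those in Definition \ref{def:pseudo}. They hold, for example, for every $d$-regular graph with $d\ge\log^{100}n$ whose nontrivial eigenvalues are at most $dn^{-1/3}$ in absolute value, since then $c_k\le\operatorname{tr}(A_G^k)/(2k)\le d^k/k$. In particular, the rotation chain mixes rapidly on Paley graphs.

We made no attempt to optimize the exponent $100$, but our method needs the degree to be a large power of $\log n$. Does Theorem \ref{thm:main} remain true for $p\ge(1+\varepsilon)\log n/n$? It would also be interesting to find the true order of the mixing time. The polynomial that comes out of our proof has very large degree, and we know of no obstacle to a bound of $n^{1+o(1)}$ when only the steps that perform a rotation are counted.

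\end{document}
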